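# A polyhedron with no net, and nets for all orthogonal polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed polyhedron, homeomorphic to a sphere and with 42 triangular faces, that cannot be unfolded to a simple polygon, wherever it is cut. The proof glues up the exterior of a hypothetical net and counts zeros and poles on the resulting Riemann surface. We also prove that every orthogonal polyhedron, of any genus, unfolds to a simple polygon by axis-parallel cuts. Unfoldings of general orthogonal polyhedra were previously known only up to genus two.

## 1. Introduction

Let $S$ be a closed polyhedral surface. A *cone point* of $S$ is a point whose total angle is not $2\pi$. Cut $S$ along a finite graph that contains all cone points, so that the cut-open surface is a closed disk. The edges of the graph may be arbitrary arcs and may cross faces.

Suppose this closed disk has a continuous injective map to the plane that is locally isometric on its interior. The image is then a **net** of $S$. If the cuts consist of line segments, a net is a simple polygon. This is the notion of unfolding used in [O] and [DK].

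### Previous results

Every convex polyhedron has a net, for example its source or star unfolding [SS, AO]. Bern, Demaine, Eppstein, Kuo, Mantler and Snoeyink [B+] found triangulated spheres that cannot be unfolded by cutting along edges. They also found a surface with boundary that cannot be unfolded at all, and asked whether a closed polyhedron can resist arbitrary cuts.

This question is Open Problem 22.3 of [DO]; see also [A+]. O'Rourke's survey [O] states it as follows: can every nonconvex polyhedron be "anycut-unfolded" to a net? It was still listed as open in September 2025 [DO′]. Earlier negative results for closed polyhedra, such as [Bi+, B+, T], confine the cuts to a prescribed graph.

The best-studied nonconvex class is that of *orthogonal polyhedra*. These are the connected closed surfaces in $\mathbb R^3$ that are finite unions of axis-parallel rectangles.

- Damian, Flatland and O'Rourke [DFO] unfolded those of genus zero, using exponentially many cuts.
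- Later work reduced the required grid refinement to quadratic [DDF] and then to linear [CY].
- Damian, Demaine, Flatland and O'Rourke [DDFO] reached genus two. They call arbitrary genus "the natural endpoint of this line of investigation" and note that genus three requires new techniques.

For higher genus, only special families have been unfolded.

### New results

**Theorem 1.** *There is a polyhedron embedded in $\mathbb R^3$, homeomorphic to a sphere and with 42 triangular faces, that has no net.*

**Theorem 2.** *Every orthogonal polyhedron, of any genus, has a net obtained by finitely many axis-parallel cuts. The net can be chosen to be a simple orthogonal polygon that meets each horizontal line in a connected set.*

Theorem 1 follows from a sharp area inequality. Put
$$\varepsilon=e^{i\pi/3},\qquad \Lambda=\mathbb Z+\mathbb Z\varepsilon,\qquad \Gamma=\{w\mapsto \varepsilon^k w+\lambda : k\in\mathbb Z,\ \lambda\in\Lambda\}.$$
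Polygons may have vertices of angle $\pi$.

**Theorem 3.** *Let $Q\subset\mathbb C$ be a simple polygon whose sides are glued in pairs by elements of $\Gamma$, each gluing reversing the direction of $\partial Q$. Suppose that*

- *the glued surface is a sphere;*
- *exactly six of its vertices have total angle $\equiv\pi/3\pmod{2\pi}$;*
- *all its other vertices have total angle $\equiv0\pmod{2\pi}$.*

*Then $\operatorname{area}(Q)\ge\sqrt3$.*

Equality holds for the regular six-pointed star with tips at the points $\varepsilon^k$, when the two sides at each tip are glued together. Our polyhedron has area $\sqrt3/2$, and any polygonal net of it would satisfy the hypotheses of Theorem 3.

### Scope

The formal definition in [B+] is more permissive than the one above. It requires only the complement of the cuts to embed, so the boundary of the unfolding may touch itself. Theorem 1 settles the question for nets. **It does not settle the version in which touching is allowed**; see the remark at the end of Section 4. Theorem 2 holds under both definitions.

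### Sources of ideas

Thurston [Th] treats the area of a cone sphere as a Hermitian form. Demaine and Kamata [DK] use the definiteness of such forms to rule out common unfoldings of pairs of convex polyhedra. Izmestiev et al. [I+] use holonomy and function theory to rule out certain triangulations of the torus. Our new step is to apply function theory to the exterior of the net.

For Theorem 2, the idea of thickening a path with monotone development comes from [DFO]. We obtain the path from an irrational rotation, as in the theory of interval exchanges.

## 2. The polyhedron

The polyhedron consists of twelve folded copies of a $30^\circ$–$60^\circ$–$90^\circ$ triangle. In $\mathbb R^3$ put
$$m=(0,0,0),\quad v=(0,\sqrt3,0),\quad p=(-1,0,2\sqrt2),\quad t_0=(9,0,0).$$
Then
$$|mv|=\sqrt3,\quad |vp|=2\sqrt3,\quad |mt_0|=9,\quad |vt_0|=\sqrt{84},\quad |pt_0|=6\sqrt3 .$$
So the triangles $vpt_0$ and $vt_0m$, laid flat side by side, form a single triangle $\Delta$ with legs $9$ and $3\sqrt3$. Its angles are $30^\circ$ at $t_0$, $60^\circ$ at $p$ and $90^\circ$ at $m$. The point $v$ lies inside its side $pm$.

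**A pleat.** In the plane $y=0$, use polar coordinates $(r,\phi)$ with $x=r\cos\phi$ and $z=r\sin\phi$. The segment $t_0p$ has equation
$$r=\rho(\phi):=\frac{9}{\cos\phi+\frac5{\sqrt2}\sin\phi},\qquad 0\le\phi\le\arccos(-\tfrac13).$$
The function $\rho$ is strictly decreasing on $[0^\circ,60^\circ]$. Define three points by their polar coordinates:
$$a=(\rho(40^\circ),40^\circ),\qquad b=(\rho(30^\circ),50^\circ),\qquad t=(9,20^\circ).$$
The path $pabtm$ consists of four segments.

| segment | equation | range |
|---|---|---|
| $pa$ | $r=\rho(\phi)$ | $40^\circ\le\phi\le\arccos(-\frac13)$ |
| $ab$ | $r=\rho(80^\circ-\phi)$ | $40^\circ\le\phi\le50^\circ$ |
| $bt$ | $r=\rho(\phi-20^\circ)$ | $20^\circ\le\phi\le50^\circ$ |
| $tm$ | $\phi=20^\circ$ | $0\le r\le 9$ |

On $[40^\circ,50^\circ]$ we have $\phi-20^\circ\le80^\circ-\phi\le\phi$, with the two equalities only at $b$ and $a$ respectively. Hence the path is simple.

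Let $C$ be the union of the triangles $vpa$, $vab$, $vbt$ and $vtm$. Since $v$ is not in the plane of the path, $C$ is an embedded disk.

The first three segments of the path are images of three consecutive parts of $pt_0$, and the last is an image of $t_0m$. In each case the isometry fixes the $y$-axis pointwise, and so fixes $v$. Thus $C$ is intrinsically isometric to $\Delta$.

**Twelve copies.** The disk $C$ lies in the region
$$K=\{y\ge0,\quad z\ge0,\quad y\le\sqrt3\,(x+1)\}.$$
Every point of the path other than $p$ has $x>-1$, and every point other than $m$ has $z>0$. So $C$ meets the three walls of $K$ exactly in the path $pabtm$, the segment $mv$ and the segment $vp$, respectively. These three arcs make up $\partial C$.

The walls meet at angles $60^\circ$, $90^\circ$ and $90^\circ$. The reflections in them generate a group of order 12 with fundamental chamber $K$. The twelve images of $C$ therefore form an embedded sphere. Let $S_0$ be this sphere, scaled by $1/18$.

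The twelve copies of $vtm$ merge in coplanar pairs to form six triangles. So $S_0$ has $36+6=42$ triangular faces.

**Lemma 4.** *The surface $S_0$ has area $\sqrt3/2$. Its cone points are six points of angle $\pi/3$ and three of angle $4\pi$. Their complement has an atlas of orientation-preserving isometric charts with transition maps in $\Gamma$.*

*Proof.* After scaling, $\Delta$ has legs $1/2$ and $1/(2\sqrt3)$, so twelve copies have area $\sqrt3/2$. The total angles are:

- $2\cdot30^\circ$ at each of the six images of $t$;
- $4\cdot180^\circ$ at each of the three images of $v$;
- $6\cdot60^\circ$ at the images of $p$, $4\cdot90^\circ$ at those of $m$, and $2\cdot180^\circ$ at those of $a$ and $b$.

Place $\Delta$ in $\mathbb C$ with $t=0$, $m=\frac12$ and $p=\frac12+\frac{i}{2\sqrt3}$. The reflections in its sides are $w\mapsto\bar w$, $w\mapsto\varepsilon\bar w$ and $w\mapsto1-\bar w$. They generate a group $G$ whose orientation-preserving elements lie in $\Gamma$.

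Two adjacent copies of $C$, laid flat side by side, are mirror images in a side of $\Delta$. So every point other than a cone point has an orientation-preserving isometric chart of the following form: on each copy of $C$, it is the identification with $\Delta$ followed by an element of $G$. Two such charts differ locally by an orientation-preserving element of $G$. ∎

## 3. Proof of the area inequality

We use three classical facts about a compact connected Riemann surface of genus $g$; see [F].

1. A nonzero holomorphic 1-form has $2g-2$ zeros.
2. A nonzero meromorphic function has equally many zeros and poles.
3. Every complex de Rham class of degree one is uniquely $[\varphi]+[\bar\omega]$, with $\varphi$ and $\omega$ holomorphic 1-forms.

Zeros and poles are counted with multiplicity.

Let $Q$ be as in Theorem 3, and suppose that $A=\operatorname{area}(Q)<\sqrt3$.

### Step 1. Glue the exterior

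Let $E=(\mathbb C\cup\{\infty\})\setminus\operatorname{int}Q$. Since $Q$ is simple, $E$ is a closed disk, and there is a homeomorphism $Q\to E$ fixing the common boundary. So gluing the sides of $E$ by the given maps produces a sphere $S^*$.

Suppose a gluing map takes the side $e$ to $e'$. It preserves the orientation of the plane and reverses that of $\partial Q$. It therefore takes the outer side of $e$ to the inner side of $e'$. Thus the two exterior half-neighborhoods fit together into a flat neighborhood.

Consider a vertex formed from $d$ corners of $Q$ with total interior angle $\theta$. Its total angle in $S^*$ is
$$\theta^*=2\pi d-\theta>0.$$
At six vertices, which we call *special*, $\theta^*=2\pi n-\pi/3$. At the others, $\theta^*=2\pi n$. In both cases $n\ge1$ is an integer depending on the vertex.

### Step 2. Remove the rotations

Take six disjoint copies $E_k=\varepsilon^kE$, for $k\in\mathbb Z/6$, each with its plane coordinate $w$. If $e$ is glued to $e'$ by $w\mapsto\varepsilon^jw+\lambda$, glue the side $\varepsilon^ke$ of $E_k$ to the side $\varepsilon^{k-j}e'$ of $E_{k-j}$ by the translation
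$$w\mapsto w+\varepsilon^{k-j}\lambda .$$
Call the resulting closed surface $X$. Multiplication by $\varepsilon$ defines a map $\sigma:X\to X$ of order six, and $X/\langle\sigma\rangle=S^*$.

Follow a ray once around a vertex of $S^*$, and lift this motion to $X$. The direction of the lifted ray turns by $\theta^*$. So a lift that starts in $E_k$ ends in $E_{k'}$, where $\varepsilon^{k'-k}=e^{i\theta^*}$.

It follows that $X\to S^*$ is totally ramified over the six special vertices and unramified elsewhere. In particular, $X$ is connected. The map $\sigma$ has six fixed points $q_1,\dots,q_6$, and all its other orbits have size six. By the Riemann–Hurwitz formula, the genus $g$ of $X$ satisfies
$$2g-2=6\cdot(-2)+6\cdot5=18. \tag{1}$$

All the gluings are translations, so $X$ is a Riemann surface carrying the meromorphic 1-form $\eta=dw$. At a vertex of $X$ of total angle $2\pi\ell$, the complex structure is given by a coordinate $s$ with $\eta=d(s^\ell)$. The form $\eta$ has these properties:

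- Its only poles are the six points $\infty_k\in E_k$. They are double poles with zero residue.
- $\sigma^*\eta=\varepsilon\eta$.
- Its periods lie in $\Lambda$, because the gluing translations do.

At $q_i$ the total angle is $6\theta^*=2\pi(6n-1)$, so $\eta=d(s^{6n-1})$ there. Hence $s\circ\sigma=\mu s$ for a constant $\mu$ with $\mu^{6n-1}=\varepsilon$ and $\mu^6=1$. That is,
$$s\circ\sigma=\varepsilon^{-1}s\qquad\text{near }q_i. \tag{2}$$

### Step 3. The periods of $\eta$ are antiholomorphic

Let $\chi(w)=w\,\beta(|w|)$, where $\beta$ is a smooth cutoff function. Choose it so that $\chi(w)=w$ on a neighborhood of $Q$ and $\chi=0$ near infinity.

The forms $d\chi$ on the six sheets fit together into a smooth closed form $\eta'$ on $X$. It has the same periods as $\eta$, and $\sigma^*\eta'=\varepsilon\eta'$.

Write $[\eta']=[\varphi]+[\bar\omega]$ with $\varphi$ and $\omega$ holomorphic. By uniqueness,
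$$\sigma^*\varphi=\varepsilon\varphi,\qquad\sigma^*\omega=\varepsilon^{-1}\omega.$$
By (2), a term $s^j\,ds$ can occur in the expansion of $\varphi$ at $q_i$ only if $\varepsilon^{-(j+1)}=\varepsilon$, that is, $j\equiv4\pmod6$. A nonzero $\varphi$ would therefore have at least 24 zeros, contradicting (1). So
$$[\eta']=[\bar\omega]. \tag{3}$$

### Step 4. The area is a degree

By (3), the periods of $\omega$ lie in $\bar\Lambda=\Lambda$. We obtain a holomorphic map
$$u:X\to\mathbb C/\Lambda,\qquad u(x)=\int_{q_1}^x\omega,$$
and it satisfies $u\circ\sigma=\varepsilon^{-1}u$.

By Stokes' theorem, the integral of $d\chi\wedge d\bar\chi$ over $Q\cup E$ is zero. The torus $\mathbb C/\Lambda$ has area $\sqrt3/2$. Using (3),
$$\frac{\sqrt3}{2}\deg u=\frac i2\int_X\omega\wedge\bar\omega=-\frac i2\int_X\eta'\wedge\overline{\eta'}=-6\cdot\frac i2\int_E d\chi\wedge d\bar\chi=6\cdot\frac i2\int_Q dw\wedge d\bar w=6A .$$
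Since $0<A<\sqrt3$, we get $0<\deg u<12$.

Each $u(q_i)$ is fixed by multiplication by $\varepsilon^{-1}$. Since $1-\varepsilon^{-1}=\varepsilon$ is a unit of $\Lambda$, this forces $u(q_i)=0$.

Let $z$ be the local primitive of $\omega$ that vanishes at $q_i$. Then $z\circ\sigma=\varepsilon^{-1}z$, so by (2) its order of vanishing is $\equiv1\pmod6$. Any other points of $u^{-1}(0)$ come in orbits of size six. As $\deg u<12$, we conclude that
$$u^{-1}(0)=\{q_1,\dots,q_6\},\quad\text{and $z$ is a local coordinate at each $q_i$.} \tag{4}$$

### Step 5. A function with too many zeros

Let $\zeta$ and $\wp=-\zeta'$ be the Weierstrass functions of $\Lambda$. Their poles are the lattice points, and their principal parts at $0$ are $1/z$ and $1/z^2$.

Since $\varepsilon\Lambda=\Lambda$, we have $\zeta(\varepsilon z)=\varepsilon^{-1}\zeta(z)$ and $\wp(\varepsilon z)=\varepsilon^{-2}\wp(z)$. In particular,
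$$\wp(z)=z^{-2}+O(z^4). \tag{5}$$

The quasi-period $\kappa(\lambda)=\zeta(z+\lambda)-\zeta(z)$ is additive in $\lambda\in\Lambda$ and satisfies $\kappa(\varepsilon\lambda)=\bar\varepsilon\,\kappa(\lambda)$. So $\kappa(\lambda)=c\bar\lambda$ for a constant $c$. We have $c\neq0$, because no elliptic function has just one simple pole.

Define
$$F(x)=\zeta\Big(\int_{q_1}^x\omega\Big)-c\int_{q_1}^x\eta ,$$
using the same path in both integrals. By (3), a change of path adds some $\lambda\in\Lambda$ to the first integral and $\bar\lambda$ to the second. The two changes cancel. So $F$ is a single-valued meromorphic function on $X$, and $F\circ\sigma=\varepsilon F$.

By (4), the poles of $F$ are the six points $q_i$ and the six points $\infty_k$. All are simple.

Near $q_i$, the function $F$ is $1/z$ plus a holomorphic function. The relations $F\circ\sigma=\varepsilon F$ and $z\circ\sigma=\varepsilon^{-1}z$ allow only powers $z^j$ with $j\equiv-1\pmod6$. Hence
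$$F=z^{-1}+O(z^5). \tag{6}$$

Now consider the meromorphic function
$$H=F^2-\wp\circ u .$$
By (5) and (6), it vanishes to order at least four at each $q_i$. By (4), it has a double pole at each $\infty_k$ and no other poles. So $H$ is a nonzero meromorphic function with exactly 12 poles and at least 24 zeros. This contradiction proves Theorem 3. ∎

## 4. Proof of Theorem 1

Suppose $Q$ is a net of $S_0$, with cut graph $T$. After moving or reflecting $Q$, the flattening map agrees near one point with a chart from Lemma 4. By continuation across the connected set $S_0\setminus T$, it is everywhere locally such a chart followed by an element of $\Gamma$.

Therefore the two boundary arcs $e,e'$ of $Q$ that come from one edge of $T$ satisfy $e'=g_e(e)$ for some $g_e\in\Gamma$. Each $g_e$ reverses the direction of $\partial Q$.

**Polygonal cuts.** If the edges of $T$ are polygonal, Lemma 4 shows that $Q$ satisfies the hypotheses of Theorem 3. But $\operatorname{area}(Q)=\sqrt3/2<\sqrt3$, a contradiction.

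**Arbitrary cuts.** Even if the arcs have positive measure,
$$\operatorname{area}(Q)=\operatorname{area}(S_0)+\operatorname{area}(T)<2\operatorname{area}(S_0)=\sqrt3 .$$
We approximate $Q$ by a simple polygon with the same gluing maps.

Draw closed disks of a common small radius about the endpoints of the boundary arcs. Choose the radius so that the disks are disjoint and each meets only short initial portions of its two incident arcs. On each arc, replace the portion from an endpoint to its last point in that endpoint's disk by a radius. This operation respects the pairings $g_e$.

The remaining middle portions are disjoint compact arcs that meet the disks only at their ends. For one arc $e$ of each pair, replace its middle portion by a uniformly close simple polygonal arc that has the same ends and otherwise avoids the disks. Use the image of this arc under $g_e$ for $e'$.

If the radius is small and the approximations are close, we obtain a simple polygon $Q'$ with the same boundary orientation. It lies in an arbitrarily small neighborhood of $Q$, so we may assume $\operatorname{area}(Q')<\sqrt3$.

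The gluing pattern is unchanged, so $Q'$ glues to a sphere. Modulo $2\pi$, the total angle at a vertex is determined by the rotation parts of the gluing maps met in going around it. These are unchanged at the old vertices, and the new vertices have total angle $2\pi$. So $Q'$ contradicts Theorem 3. ∎

**Remark.** The simplicity of $Q$, used in Step 1, is essential. The surface $S_0$ splits into two flat three-pointed stars, centered at the images of $p$, and three flat rhombi, centered at the images of $m$. Lay the rhombi in the three notches of one star, and attach the other star to the far side of one rhombus. This gives a connected layout with disjoint interiors, but it has slits of width zero. Thus $S_0$ unfolds if touching is allowed, and the two definitions of unfoldability are inequivalent.

## 5. Orthogonal polyhedra

We now prove Theorem 2. We find one path that crosses every part of the surface. We then cut the surface into one piece for each crossing and stack the pieces in the order of the path.

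### Belts and rings

Let $P$ be an orthogonal polyhedron. Slice it by all axis-perpendicular planes through corners of its rectangles. Add one more horizontal plane, called a *middle plane*, between each two consecutive horizontal planes.

This divides $P$ into $N$ rectangular *cells*, and each cell edge lies in exactly two cells. An *$x$-cell* is a cell perpendicular to the $x$-axis, and similarly for $y$ and $z$. Left and right always refer to the view from outside $P$.

- Gluing the $x$-cells and $y$-cells along their vertical edges gives flat cylinders, called *belts*. The two boundary circles of a belt are its *rims*. One rim of each belt lies in a middle plane.
- A cell edge parallel to the $y$-axis is a *gate*. Gluing the $x$-cells and $z$-cells along gates gives cylinders, called *rings*.

Every belt and every ring contains an $x$-cell, since otherwise it would run forever in the $x$-direction.

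**Lemma 5.** *Any two $x$-cells are joined by a sequence of $x$-cells in which consecutive cells share a belt or a ring.*

*Proof.* Color one equivalence class of $x$-cells red and all other $x$-cells blue. Give each $y$-cell the color of the $x$-cells of its belt, and each $z$-cell the color of the $x$-cells of its ring.

Cells that share an edge parallel to the $y$- or $z$-axis have the same color. So all edges that separate red from blue are parallel to the $x$-axis.

The cells around a grid vertex form a cycle, so an even number of separating edges meet there. If any separating edge existed, an endpoint of such an edge with largest $x$-coordinate would meet exactly one. Hence there are none. Since $P$ is connected, every cell is red. ∎

A *state* is an $x$-cell together with a choice of one of its gates as the entrance. The other gate is its exit. Define two permutations of the states.

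- $U(d)$ is obtained by leaving $d$ through its exit and following the ring, across any $z$-cells, into the next $x$-cell.
- $R(d)$ is the next $x$-cell on the traveler's right in the same belt, skipping $y$-cells, entered from the same rim.

Fix a state $d_1$ whose entrance lies in a middle plane. Let $D$ be its orbit under $\langle U,R\rangle$, and put $n=|D|\le2N$. By Lemma 5, $D$ contains a state on every $x$-cell.

### A word that visits every state

Let the letter $0$ act on $D$ as $U$, and the letter $1$ as $U\circ R$. Words are read from left to right. The Fibonacci words are
$$W_0=0,\qquad W_1=01,\qquad W_{k+1}=W_kW_{k-1}.$$

**Lemma 6.** *For all $d,d^*\in D$, some nonempty prefix of $W_{3n}$ takes $d$ to $d^*$.*

*Proof.* Fix $d^*$. Let $M_k$ be the set of states in $D$ that some nonempty prefix of $W_k$ takes to $d^*$. Then $\emptyset\ne M_0\subseteq M_1\subseteq\cdots$. For $k\ge1$, if $W_k$ takes $d$ into $M_{k-1}$, then $d\in M_{k+1}$.

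Suppose $M_{k-1}=M_{k+2}$. This finite set is then closed under the inverses of the permutations $W_k$ and $W_{k+1}$. It is therefore invariant under the group they generate. Running the recursion backwards shows that this group contains the actions of both letters. So the set is all of $D$.

Thus the sequence $M_0,M_3,M_6,\dots$ grows strictly until it reaches $D$, and $M_{3n}=D$. ∎

Put $\alpha=(3-\sqrt5)/2$. We use the classical fact that each $W_k$ is a prefix of the infinite word whose $j$th letter, for $j\ge1$, is
$$\lfloor(j+1)\alpha\rfloor-\lfloor j\alpha\rfloor ; \tag{7}$$
see [L, Chapter 2].

### The thread

Describe the position of a traveler on a gate by the fraction of the gate on the traveler's left. Write $\{\cdot\}$ for the fractional part. We define a path on $P$, the *thread*, in steps $j=1,2,\dots$

Step $j$ starts on the entrance of a state $d_j$, at position $\{j\alpha\}$.

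1. Cross the belt to its other rim. Arrive at the exit of $d_j$ if $\{j\alpha\}+\alpha<1$, and at the exit of $R(d_j)$ otherwise. In both cases arrive at position $\{(j+1)\alpha\}$.
2. Continue straight across any $z$-cells to the entrance of the next state $d_{j+1}$.

The state $d_{j+1}$ is obtained from $d_j$ by the letter (7).

Take $|W_{3n}|$ steps, and one more if needed to end in a middle plane. The number of steps is $L\le2^{6N}+1$. The thread has four properties.

**(a) It crosses every belt and every $z$-cell.** By Lemma 6, every state in $D$ is reached at the end of a step. The set $D$ is $U$-invariant and meets every ring, so every $z$-cell is crossed.

For belts, note that Lemma 6 gives the same conclusion for $W_{3n-3}$: its proof shows $M_{3n-3}=D$, since $M_0\neq\emptyset$. So every state is reached before the last step, and its belt is then crossed.

**(b) Its ends lie on gates that border no $z$-cell.** Both ends are in middle planes.

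**(c) It visits no point of a gate twice, and no endpoint of a gate.** Between two consecutive belt crossings it meets distinct gates, all at the same position. A coincidence between different such stretches would give $\{j\alpha\}=\{j'\alpha\}$ or $\{j\alpha\}=1-\{j'\alpha\}$ for distinct positive integers $j,j'$. An endpoint would give $\{j\alpha\}=0$. All of these are impossible because $\alpha$ is irrational.

**(d) The crossings of a belt occur in the same cyclic order on both rims.** Collapse the $y$-cells of the belt and rescale its $x$-cells to unit squares. The belt becomes $(\mathbb R/\ell\mathbb Z)\times[0,1]$, where $\ell$ is its number of $x$-cells. An upward crossing goes from some $(s,0)$ to $(s+\alpha,1)$. A downward crossing also drifts to its own right, so it goes from some $(s+\alpha,1)$ to $(s,0)$. Thus one rotation matches the two ends of every crossing.

### Cutting

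If the thread meets a gate in $k\ge1$ points, divide the gate into $k$ equal segments, called *doors*. Assign the doors to the points in order. Each crossing of a belt or a $z$-cell now has an entrance door and an exit door.

We cut $P$ into flat pieces, one for each crossing, with the following property.

> $(*)$ When a piece is drawn with the thread running upward, it is a polygon lying between two horizontal lines, and it meets them exactly in its bottom and top sides. The entrance door lies at the right end of the bottom side. The exit door lies at the left end of the top side.

*A $z$-cell crossed $k$ times.* Here $k\ge1$ by (a). By (b) and (c), each of its two gates has exactly $k$ doors, and the crossings match them in order. Cut the cell into the $k$ corresponding rectangles. The top and bottom of each rectangle are its doors, so $(*)$ holds.

*A belt crossed $k$ times.* Again $k\ge1$. Unroll the belt periodically onto a strip $\mathbb R\times[0,h]$. By (d), we can list the doors of its crossings from left to right as
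$$[l_i,r_i]\times\{0\}\quad\text{and}\quad[l'_i,r'_i]\times\{h\}\qquad(i\in\mathbb Z).$$
Here equal indices belong to the same crossing, and $i\mapsto i+k$ corresponds to one turn around the belt.

Cut from $(r_{i-1},0)$ to $(l'_i,h)$ for every $i$. These segments are disjoint, and they divide the belt into $k$ trapezoids. The $i$th has bottom side $[r_{i-1},r_i]$ and top side $[l'_i,l'_{i+1}]$.

Its lower door is at the right end of its bottom, and its upper door is at the left end of its top. This description is unchanged by a half-turn. So $(*)$ holds whichever way the thread crosses.

Finally, replace the slanted cuts by nearby disjoint staircases with the same endpoints, beginning and ending with vertical segments. Property $(*)$ is preserved, and all cuts are now axis-parallel. Each piece still meets every horizontal line in a connected set.

### Stacking

Place the pieces in the plane in the order of the thread, with the thread running upward. Join the exit door of each piece to the entrance door of the next, as they are joined on $P$.

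The pieces occupy consecutive horizontal slabs, so nonconsecutive pieces are disjoint. Two consecutive pieces can meet only on the line between their slabs.

By $(*)$, the top of the lower piece starts at the left end of the common door and extends to the right. The bottom of the upper piece starts at the right end of that door and extends to the left. So the two pieces intersect exactly in the door.

The union is therefore a simple orthogonal polygon, and it meets each horizontal line in a connected set. Since the pieces tile $P$, it is a net of $P$. This proves Theorem 2. ∎

**Number of cuts.** Rescale all cells to unit squares. Each door then has length at least $1/(L+1)$, and the indices can be chosen so that each slanted cut has horizontal extent at most $2N$. Staircases with $O(NL)$ steps therefore suffice. In total the construction uses $O(NL^2)=2^{O(N)}$ cut segments. For genus at most two, [CY] and [DDFO] use far fewer cuts.
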